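\documentclass[twocolumn,prl]{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\Mmax}{M_{\max}}
\newcommand{\Minf}{M_{\infty}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{A tricritical point of the collisionless dynamics
in a system with long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Out-of-equilibrium phase transitions in long-range systems are usually
predicted from a hypothesis about the relaxed state, such as Lynden-Bell's
maximum entropy principle. For the Hamiltonian Mean Field model we derive
such transitions from the Vlasov equation alone, with estimates valid for all
times. We start near a homogeneous state whose momentum profile falls from
its maximum like $|p|^{\nu}$. A second order and a first order line for the
peak magnetization meet at a tricritical value $\nu_*$, which is universal
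and lies between $3$ and $4$. For $\nu<\nu_*$ the peak and the late-time
amplitude both have the critical exponent $2/(\nu-1)$. This proves the
trapping scaling for Gaussian and Fermi--Dirac profiles. For $\nu\ge5$, and
for the water-bag, we prove that the late-time amplitude jumps as well.
\end{abstract}

\maketitle

At thermal equilibrium, the order of a phase transition can be read from a
thermodynamic potential. A system with {\it long-range} interactions may take
too long to reach equilibrium for this to be useful. When the number $N$ of
particles is large, it follows the Vlasov equation and lingers in Quasi
Stationary States (QSSs) that depend on its preparation~\cite{YBBDR}.
Transitions between such states belong to the dynamics, and no potential is
known in advance to govern them.

Antoniazzi, Fanelli, Ruffo and Yamaguchi~\cite{AFRY} used Lynden-Bell's
entropy~\cite{LB} as such a potential. For rectangular water-bags in the
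Hamiltonian Mean Field (HMF) model~\cite{AR}, they predicted first and second
order lines joined at a tricritical point. The point was later located more
precisely~\cite{refine}. The entropy hypothesis, however, can give the wrong
order of the transition~\cite{PL}. A second line of work starts from weakly
unstable homogeneous states. For a rounded momentum profile, formal
expansions give a continuous transition with exponent $2$, the {\it trapping
scaling}~\cite{trapping}. Using an approximate self-consistent equation and
simulations, Yamaguchi and Barr\'e~\cite{YB} found a discontinuous transition
when the top of the profile is quartic or flatter. Teles, Pakter and
Levin~\cite{TPL} proposed a theory based on adiabatic local mixing, and the
reach of these approximations is being debated~\cite{debate}. The rigorous
results concern the stability or instability of a given steady
state~\cite{LLM,rigorous}, most recently the linear stability of weakly
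magnetized ones~\cite{BGHP}. To our knowledge, neither the order of the
transition nor its exponent has been proved from the dynamics.

In this Letter we prove both, with no assumption on mixing or on the form of
the relaxed state. We also show that the order changes before the top becomes
quartic, at a {\it tricritical point} where the jump shrinks to zero. Its
position is the unique root of an explicit equation.

The HMF model describes $N$ rotators, with angles $\theta_j$ and momenta
$p_j$, through the Hamiltonian
\begin{equation}
H=\sum_{j}\frac{p_j^2}{2}
+\frac1{2N}\sum_{i,j}[1-\cos(\theta_i-\theta_j)].
\end{equation}
We let $N\to\infty$ first~\cite{BH}. As in Ref.~\cite{AFRY}, the one-body
distribution $f$ is symmetric under $(\theta,p)\to(-\theta,-p)$. It then obeys
\begin{equation}
\partial_tf+p\,\partial_\theta f-M\sin\theta\,\partial_pf=0,
\quad M=\int f\cos\theta .
\label{eq:vlasov}
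\end{equation}
Integrals without a differential are over phase space. Solutions exist for
all times, are carried by an area-preserving flow, and conserve the energy
$U=\int fp^2/2+(1-M^2)/2$.

Consider a homogeneous state $F(p)$ of finite energy, even and nonincreasing
in $|p|$. It is a superposition of water-bags of half-width $w$,
\begin{equation}
F=\Big\langle\frac{\ind_{|p|<w}}{4\pi w}\Big\rangle ,
\end{equation}
where $\langle\cdot\rangle$ is the average over the probability measure
$d\mu=-4\pi w\,dF(w)$. We say that $F$ has {\it flatness} $\nu>1$ if $\mu$
has a density such that $w^{-\nu}d\mu/dw$ is bounded and tends to some
$\rho>0$ as $w\to0$. Then $F(0)-F(p)\propto|p|^\nu$ for small $p$. Gaussian
and Fermi--Dirac profiles have $\nu=2$. We assign $\nu=\infty$ to the
water-bag.

We vary $U$ by dilating $F$ in momentum. The linear stability threshold is
$\langle w^{-2}\rangle=2$~\cite{YBBDR}, so the critical energy and the
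reduced distance from it are
\begin{equation}
U_c=\frac12+\frac{\langle w^2\rangle\langle w^{-2}\rangle}{12},
\qquad \eps=\frac{U_c-U}{U_c-1/2}.
\end{equation}
From now on $\mu$ and $\rho$ refer to the profile at $U_c$. A family that
covers all flatnesses is
\begin{equation}
F\propto\Big(1-\Big|\frac p\Delta\Big|^\nu\Big)_+,\quad
U_c=\frac12+\frac{(\nu+1)^2}{12(\nu-1)(\nu+3)} .
\label{eq:family}
\end{equation}
As $\nu\to\infty$ it tends to the water-bag, with $U_c=7/12$.

To seed the instability we bend the level sets of $F$ and keep their areas.
Let $H_h=p^2/2-h\cos\theta$, let $G_w(h)=\{H_h<E_w\}$ be its sublevel set of
area $4\pi w$, and put
\begin{equation}
f_h=\Big\langle\frac{\ind_{G_w(h)}}{4\pi w}\Big\rangle .
\end{equation}
The initial condition is $f_b$, with a small seed $b>0$. The order parameters
are the peak and the late-time amplitude,
\begin{equation}
\Mmax=\sup_{t\ge0}|M(t)|,\qquad \Minf=\limsup_{t\to\infty}|M(t)|,
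\end{equation}
in the limit $b\to0$ at fixed $U$. All bounds below hold for every limit
point as $b\to0$. If $M(t)$ settles to a QSS value, that value is the
late-time amplitude.

The phase diagram is controlled by one function of the simple pendulum. Define
\begin{gather}
n(w)=\frac1{4\pi}\int_{G_w(1)}\cos\theta,\qquad Q(w)=2w\,n(w),\nonumber\\
B(\nu)=\frac12\int_0^\infty[Q(w)-1]\,w^{\nu-2}dw
\label{eq:B}
\end{gather}
for $1<\nu<5$. We shall prove the following statements, where $c$ and $C$
denote positive constants independent of $\eps$ and $b$.

(i) {\it $B$ has exactly one zero $\nu_*$, where it passes from negative to
positive values, and $3<\nu_*<4$.}

(ii) {\it For $U>U_c$, $\Mmax=0$. For $U<U_c$ and each small seed,
$\inf_tM(t)>0$.}

(iii) {\it For $1<\nu<\nu_*$ the transition is continuous. As
$\eps\downarrow0$,}
\begin{gather}
c\,\eps^{\beta}\le\Minf\le\Mmax\le[1+o(1)]\,\mathcal A\,\eps^\beta,
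\label{eq:second}\\
\beta=\frac2{\nu-1},\qquad
\mathcal A=\Big[\frac{\nu+3}{4\rho|B(\nu)|}\Big]^{\beta}.\nonumber
\end{gather}
{\it For $3<\nu<\nu_*$, $\Mmax/\eps^\beta\to\mathcal A$. The lower bound in
(\ref{eq:second}) holds for all $\nu<5$.}

(iv) {\it For $\nu_*<\nu\le\infty$ the transition is discontinuous:
$\Mmax\ge c$ for all small $\eps>0$. For $5\le\nu\le\infty$, also
$\Minf\ge c$.}

(v) {\it In the family (\ref{eq:family}), uniformly for small $\eps>0$ and
small $\nu-\nu_*\ge0$,}
\begin{equation}
\Mmax\le C\big[\eps^{1/2}+(\nu-\nu_*)^{2/(5-\nu)}\big].
\label{eq:tri}
\end{equation}

(vi) {\it For the rectangular water-bags of Ref.~\cite{AFRY}, in the limit of
vanishing initial magnetization $M_0$, $\Mmax=0$ for $U>7/12$, whereas
$\Mmax\ge c$ for all $U$ slightly below $7/12$.}

In the control plane $(\nu,U)$ of the family (\ref{eq:family}), the curve
$U_c(\nu)$ is therefore a second order line for $\nu<\nu_*$ and a first order
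line for $\nu>\nu_*$. By (v) the jump vanishes where the two lines meet. This
is the tricritical point, and its energy lies between $151/252$ and $11/18$.

Two remarks are in order. First, $\nu_*$ does not depend on the rest of the
profile. Since $2<\nu_*<4$, quadratic and quartic tops fall on opposite sides
of it, in agreement with Ref.~\cite{YB}. Second, the results have definite
limits. For $\nu_*<\nu<5$ we prove the jump of $\Mmax$, but not that of
$\Minf$. We do not prove that $M(t)$ converges, or that (\ref{eq:tri}) is
sharp. Our second control parameter is $\nu$, and we make no claim about
rectangles with finite $M_0$.

We begin the proof with the conservation laws. Rescale
$p\to p/\sqrt{1-\eps}$ and $t\to t\sqrt{1-\eps}$. The profile becomes the
critical one, with $\langle w^{-2}\rangle=2$, and the particles move under
$H_h$ with
\begin{equation}
h(t)=M(t)/(1-\eps).
\end{equation}
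At all times $f=\langle\ind_{A_w}/4\pi w\rangle$, where $A_w(t)$ is carried
by the flow and has area $4\pi w$. The conserved energy, measured from that
of $F$, splits as
\begin{equation}
\cE=\int\frac{p^2}2(f-F)-\frac{1-\eps}2h^2=\Phi(h)+D,
\label{eq:split}
\end{equation}
where
\begin{gather*}
\Phi(h)=\frac{1-\eps}2h^2+\int H_hf_h-\int\frac{p^2}2F,\\
D=\int H_h(f-f_h)=\langle D_w\rangle,\\
D_w=\frac1{4\pi w}\int_{S_w}|H_h-E_w| .
\end{gather*}
Here $S_w$ is the symmetric difference of $A_w$ and $G_w(h)$, and we used the
equality of their areas. In particular $D\ge0$. The even function $\Phi$ is
the reduced energy of Lemou, Luz and M\'ehats~\cite{LLM}. The use of
conservation laws to bound an instability goes back to Ref.~\cite{Gardner}.

The inequality $\int H_h(f-f_h)\ge0$ remains true if $f$ is first sheared by
$p\to p+\lambda\sin\theta$. Since $\dot M=-\int fp\sin\theta$, this gives
$D-\lambda\dot M+\lambda^2/2\ge0$ for all $\lambda$, that is,
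\begin{equation}
\dot M^2\le2D .
\label{eq:speed}
\end{equation}
Because $f_h$ minimizes $\int H_hf$, only the explicit dependence on $h$
contributes to $\Phi'$. By scaling, for $h>0$,
\begin{align}
\Phi'(h)&=(1-\eps)h-\int f_h\cos\theta\nonumber\\
&=-\eps h-\frac h2\Big\langle\frac{Q(w/\sqrt h)-1}{w^2}\Big\rangle .
\label{eq:dPhi}
\end{align}

We next study $Q$ and prove (i). The separatrix of $H_1$ corresponds to
$w_s=4/\pi$. For $w\ge w_s$ put $x=1/E_w\in(0,1]$ and $q=\sqrt{2/x}$.
Expanding the boundary $p=q\sqrt{1+x\cos\theta}$ gives
\begin{gather*}
w=q(1-s),\qquad s=\sum_{j\ge1}a_jx^{2j},\\
Q=(1-s)\Big(1+\sum_{j\ge1}\frac{4j-1}{j+1}a_jx^{2j}\Big),
\end{gather*}
with $a_j=|\binom{1/2}{2j}|\binom{2j}{j}4^{-j}$. Thus $a_1=1/16$ and
$a_2=15/1024$. At $x=1$ the two factors of $Q$ equal $2\sqrt2/\pi$ and
$8\sqrt2/(3\pi)$. Write $s=s_1+s_2$ with $s_1=x^2/16$, so that
$a_2x^4\le s_2<0.0375$. Then
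\[
Q\ge(1-s)\big(1+\tfrac32s_1+\tfrac73s_2\big)
\ge1+\tfrac12s_1-\tfrac32s_1^2+s_2 .
\]
Also $Q-1\le\sum_j\frac{3j-2}{j+1}a_jx^{2j}$, a series with positive terms
whose sum at $x=1$ is below $0.101$. Hence
\begin{equation}
\frac{x^2}{32}+\frac{9x^4}{1024}\le Q-1\le\frac{x^2}{32}+0.07x^4 .
\label{eq:Qout}
\end{equation}
So $Q>1$ for $w\ge w_s$, and $Q-1\sim1/(8w^4)$ at infinity. The integral
(\ref{eq:B}) converges for $1<\nu<5$.

For $w\le w_s$ put $m=(1+E_w)/2$. In terms of the complete elliptic integrals
$\mathsf K,\mathsf E$ of parameter $m$,
\begin{align*}
w&=\tfrac4\pi[\mathsf E-(1-m)\mathsf K],\\
n&=\tfrac4{3\pi}[(2m-1)\mathsf E+(1-m)\mathsf K].
\end{align*}
The slope $dn/dw=2\mathsf E/\mathsf K-1$ decreases. Hence $n$ is concave and
$Q$ is log-concave on $(0,w_s]$. As $Q(0)=0$ and $Q(w_s)>1$, the function
$Q-1$ changes sign exactly once on $(0,\infty)$, at some $w_0$.
Differentiation under the integral shows that $w_0^{-\nu}B(\nu)$ is strictly
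increasing.

It remains to find the signs of $B(3)$ and $B(4)$. The tabulated values of
$\mathsf K$ and $\mathsf E$~\cite{AS} give
\[
\begin{array}{c|cccc}
m&\mathsf K&\mathsf E&w&n\\ \hline
0.5&1.85407&1.35064&0.5394&0.3934\\
0.7&2.07536&1.24167&0.7882&0.4750\\
0.9&2.57809&1.10477&1.0784&0.4845
\end{array}
\]
and the end values are $n(0)=0$ and $n(w_s)=4/(3\pi)$. Bounding $n$ by its
tangent at $m=0.9$ gives
\[
\int_0^{w_s}(Q-1)w\,dw<0.692-0.810=-0.118 .
\]
By (\ref{eq:Qout}) and $x\le2/w^2$, the range $w>w_s$ contributes less than
$0.083$. Thus $B(3)<0$. For $\nu=4$ we bound $n$ from below by its four
chords. They contribute at least $0.0132$, $0.0664$, $0.2320$ and $0.2881$ to
$\int2w^3n\,dw$, so
\[
\int_0^{w_s}(Q-1)w^2dw>0.599-0.689=-0.090 .
\]
Outside the separatrix $dw/dq\ge1+3s$ and $(1-s)^2(1+3s)\ge1$. Therefore
$w^2dw\ge q^2dq$, and this range contributes at least
\[
\int_{\sqrt2}^\infty\Big(\frac1{8q^2}+\frac9{64q^6}\Big)dq>0.093 .
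\]
Thus $B(4)>0$, which proves (i).

The upper bounds now follow from the shape of $\Phi$. Set
$\gamma=\min\{(\nu-1)/2,\,5/2\}$. For $\nu<5$, dominated convergence in
(\ref{eq:dPhi}) gives, as $h\downarrow0$,
\begin{equation}
-\Phi'(h)=\eps h+[\rho B(\nu)+o(1)]\,h^{1+\gamma},
\label{eq:landau}
\end{equation}
where the $o(1)$ does not depend on $\eps$. The last term is replaced, to
leading order, by $\rho h^3\ln(1/h)/32$ for $\nu=5$, and by
$\langle w^{-6}\rangle h^3/16$ for $\nu>5$.

For the initial state $f_b$ one has $h(0)>0$, $h(0)\to0$ as $b\to0$, and
$\cE=\Phi(b)-(1-\eps)[h(0)-b]^2/2$. Hence
\begin{equation}
\Phi(h(t))\le\cE\le\Phi(b)\quad\text{for all }t.
\label{eq:barrier}
\end{equation}
For small seeds, $h(t)$ cannot cross a given point where $\Phi>0$. If
$\eps<0$ there are such points arbitrarily close to zero. If $\eps>0$, then
$\Phi(b)<0=\Phi(0)$ and $h(t)$ stays away from zero. This proves (ii). If
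$B<0$, then $\Phi$ is positive at $h=(1+\delta)\mathcal A\eps^\beta$ for any
fixed $\delta>0$ and small $\eps$. This is the upper bound in
(\ref{eq:second}).

For the family (\ref{eq:family}), $d\mu/dw$ equals $\rho w^\nu$ on
$[0,\Delta]$. The average in (\ref{eq:dPhi}) is then the integral defining
$B$, minus its positive tail $w>\Delta$. Uniformly for $\nu_*\le\nu\le4$ and
small $h$, we obtain
\[
\Phi(h)\ge-\tfrac12\eps h^2-C(\nu-\nu_*)h^{2+\gamma}+ch^4 .
\]
This proves (v).

The lower bounds require the equation of motion. Until we return to the
rectangles, $\eps>0$ is small, $\cE<0$ and $h>0$. Define
\[
\Omega(h)=\eps+
\begin{cases}
h^\gamma,&\nu<5,\\ h^2\ln(1/h),&\nu=5,\\ h^2,&\nu>5.
\end{cases}
\]
For small $h$, Eqs.~(\ref{eq:split}), (\ref{eq:speed}) and the expansions of
$\Phi'$ imply
\begin{equation}
D\le Ch^2\Omega,\qquad|\dot h|\le Ch\sqrt\Omega .
\label{eq:apriori}
\end{equation}

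We need to know how well $D$ controls $f-f_h$. We claim that, if
$|\varphi|\le(\sigma+|p|)^{-k}$ with $\sigma,k>0$ and $k\ne\gamma$, then
\begin{multline}
\Big|\int\varphi\,(f-f_h)\Big|\le
C\big[\sigma^{\min(\gamma-k,0)}\sqrt D\\
+\sigma^{-k-2}D+\sigma^{-k}h^{1+\gamma}\big].
\label{eq:control}
\end{multline}
To see this, define the action $J_h(\theta,p)$ by $H_h=E_J$, so that
$\{J<w\}$ has area $4\pi w$. Comparison with horizontal strips gives
$|E_J-J^2/2|\le h$, hence $|J^2-p^2|\le4h$. On an orbit with $J\ge3\sqrt h$
we thus have $|p|\ge J/2$. There $dE_J/dJ$ is the harmonic mean of $|p|$ over
$\theta$, so it too is at least $J/2$. For $w\ge6\sqrt h$ it follows that
$|H_h-E_w|\ge w|J-w|/8$ everywhere.

Put $\delta_w=|S_w|/4\pi w$, and let $\delta_w'$ be the part of $\delta_w$
coming from $J<w/2$. Any set $S$ satisfies $\int_S|J-w|\ge|S|^2/16\pi$.
Therefore
\begin{equation}
\delta_w\le C\frac{\sqrt{D_w}}w,\quad
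\delta_w'\le C\frac{D_w}{w^2}\quad(w\ge6\sqrt h).
\label{eq:layer}
\end{equation}
The layers $w<6\sqrt h$ have $\delta_w\le2$ and total weight
$O(h^{1+\gamma})$. They give the last term of (\ref{eq:control}). Any other
layer contributes at most $C(\sigma+w)^{-k}\delta_w$, plus
$\sigma^{-k}\delta'_w$ if $w>\sigma$, because $|p|\ge w/4$ where $J\ge w/2$.
Finally, $\mu((0,w])\le Cw^{2\gamma+2}$ implies
\[
\langle w^{-2}(\sigma+w)^{-2k}\rangle\le C\sigma^{2\min(\gamma-k,0)} .
\]
The Cauchy--Schwarz inequality now gives (\ref{eq:control}).

We now construct a bounded quantity that decreases as long as $h$ is small.
This strategy is borrowed from the instability theory of solitary
waves~\cite{GSS}. Let $\cL=p\,\partial_\theta-h\sin\theta\,\partial_p$. Since
$f_h$ is a function of $H_h$, we have $\int f_h\cL\chi=0$. Hence, for a
time-independent $\chi$,
\[
\frac d{dt}\int\chi f=\int(\cL\chi)(f-f_h).
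\]
Take $g(p)=p/(p^2+\sigma^2)$ and $V=\int fg\sin\theta$. Using
$\int(f-f_h)\cos\theta=\Phi'(h)$ we find the exact identity
\begin{gather}
\dot V=\Phi'(h)-\int\varphi\,(f-f_h),\label{eq:virial}\\
\varphi=\frac{\sigma^2\cos\theta}{p^2+\sigma^2}+hg'\sin^2\theta ,\nonumber
\end{gather}
where $|\varphi|\le C(\sigma^2+h)(\sigma+|p|)^{-2}$.

Let $\nu<5$, so that $\gamma<2$. Choose $\sigma^\gamma=\kappa\sqrt\eps$, with
$\kappa$ a small constant, and put
$h_\eps=\kappa\sigma^2\propto\eps^\beta$. For $h\le h_\eps$ we have
$h^\gamma\le\kappa^2\eps$ and $D\le C\eps h^2$. By (\ref{eq:control}) with
$k=2$, the integral in (\ref{eq:virial}) is bounded by
\[
C[\sigma^\gamma\sqrt D+D/\sigma^2+h^{1+\gamma}]\le C\kappa\,\eps h ,
\]
with $C$ independent of $\kappa$. Fixing $\kappa$ small enough, we get
\begin{equation}
\dot V\le-\eps h/2\quad\text{whenever }h\le h_\eps .
\label{eq:mono}
\end{equation}
But $|V|\le1/2\sigma$, and $h$ stays away from zero. So $h$ exceeds $h_\eps$
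at arbitrarily late times. This proves the lower bound in (\ref{eq:second}).

For $3<\nu<5$ we can say more. Since $g$ is odd, $V(0)=0$ and
$\int f_hg\sin\theta=0$. For $h\le h_\eps$, (\ref{eq:control}) with
$k=1<\gamma$ gives $|V|\le C\sqrt\eps\,h$. Integrating (\ref{eq:mono}), we
obtain
\begin{equation}
\sqrt\eps\int_0^th\,dt'\le Ch(t)
\label{eq:memory}
\end{equation}
up to the first time that $h$ reaches $h_\eps$.

Near $\nu_*$ these estimates are not enough, because the bound on the integral
in (\ref{eq:virial}) is of the same order as $\rho Bh^{1+\gamma}$. We now
show that for $3<\nu<5$ the field varies so slowly that this integral is
negligible.

Consider a sequence of solutions, times $t_0$ and scales $L\to0$, with
$\eps/L^\gamma\to a\in[0,\infty)$. Put
\[
\tau=L^{\gamma/2}(t-t_0),\quad u_L=h/L,\quad
\eta=L^{(\gamma-1)/2}\to0 .
\]
Assume that $h/L\to0$ at $t=0$ and that $h/L\ge c$ at $t=t_0$. Assume also
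that $\sup u_L$ and $\int u_L^{1+\gamma}d\tau$, taken over $0\le t\le t_0$,
stay bounded. We claim that a subsequence of $u_L$ converges, locally
uniformly on $\tau\le0$, to a positive solution of
\begin{gather}
Iu'=v,\qquad v'=au+\rho Bu^{1+\gamma},\nonumber\\
\frac{v^2}{I}=au^2+\frac{2\rho B}{2+\gamma}u^{2+\gamma},
\label{eq:slow}
\end{gather}
where $I=\langle w^{-4}\rangle/2$ and $u,v\to0$ as $\tau\to-\infty$. If $u_L$
is bounded for all times, the same holds on the whole line.

We first establish compactness. By (\ref{eq:apriori}), $|u_L'|\le Cu_L$.
Hence the initial time recedes to $\tau=-\infty$, and a subsequence converges
to a Lipschitz function $u>0$. The integral bound forces $u\to0$ at
$-\infty$. Now take $\sigma=\sqrt L$ in $V$, and put
$v_L=-V/L^{1+\gamma/2}$. Since $D\le CL^{2+\gamma}u_L^2$,
Eqs.~(\ref{eq:landau}), (\ref{eq:control}) and (\ref{eq:virial}) give
$|v_L|\le Cu_L$ and
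\begin{gather}
v_L'=au_L+\rho Bu_L^{1+\gamma}+e_L+o(1),\label{eq:vL}\\
e_L=L^{-1-\gamma}\int\varphi\,(f-f_h)=O(1).\nonumber
\end{gather}
So we may also assume that $v_L\to v$ locally uniformly.

To relate $v$ to $u'$, introduce $X=\int f\cos\theta/(p^2+\sigma^2)$. It
satisfies
\begin{equation}
\dot X=-V+h\int\frac{p\sin2\theta}{(p^2+\sigma^2)^2}(f-f_h).
\label{eq:X}
\end{equation}
By (\ref{eq:control}) with $k=3$, the last term is $O(L^{\gamma+1/2})$. With
$k=2$, replacing $f$ by $f_h$ changes $X$ by $O(L^\gamma)$. For
$w\ge6\sqrt h$ the boundary of $G_w$ is
$|p|=w+(h/w)\cos\theta+O(h^2/w^3)$. This layer of $f_h$ contributes
\[
\frac h{2w^2(w^2+\sigma^2)}+O(h^2/w^6)
\]
to $X$, and the thinner layers contribute $O(L^\gamma)$ in total. Averaging
over $w$ gives $X=Ih+O(L^\gamma)$. Hence $\tilde u_L=X/(IL)$ satisfies
\begin{equation}
\tilde u_L-u_L=O(\eta^2),\qquad I\tilde u_L'=v_L+O(\eta).
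\label{eq:smooth}
\end{equation}
Thus $Iu'=v$, and $\tilde u_L$ converges together with its derivative.

The next step is the conservation of the action, including across the
separatrix. This is classical for a prescribed smooth field~\cite{adiabatic}.
We adapt the averaging argument so that it needs only (\ref{eq:smooth}). In
the variables $\theta$ and $P=p/\sqrt L$, let $\xi_L$ be the indicator of
$A_w$, with $w/\sqrt L$ fixed. It obeys
\[
\eta\,\partial_\tau\xi_L+P\,\partial_\theta\xi_L
-u_L\sin\theta\,\partial_P\xi_L=0 .
\]
Any weak-$*$ limit of $\xi_L$ is therefore invariant under the flow of
$H_{u(\tau)}$, for almost every $\tau$. Let $J=J_{\tilde u_L}(\theta,P)$, and
let $\psi$ be smooth with compact support in $[0,\infty)$. Then
\begin{multline}
\frac d{d\tau}\int\psi(J)\xi_L
=\tilde u_L'\int\frac{\psi'(J)}{dE_J/dJ}
(\overline{\cos\theta}-\cos\theta)\,\xi_L\\
-\frac{u_L-\tilde u_L}\eta\int\frac{\psi'(J)}{dE_J/dJ}P\sin\theta\,\xi_L ,
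\label{eq:action}
\end{multline}
where the bar is the time average on a frozen orbit. The factor
$(dE_J/dJ)^{-1}$ diverges only logarithmically at the separatrix, as the
period does. Both kernels are thus integrable, and continuous in $L^1$ as
functions of $\tilde u_L>0$. This also justifies (\ref{eq:action}), by
mollification.

The second term of (\ref{eq:action}) is $O(\eta)$. The first kernel has zero
mean on every orbit, so it integrates to zero against the weak limit of
$\xi_L$. The change of $\int\psi(J)\xi_L$ between two fixed times
$\tau_1<\tau$ therefore tends to zero. Letting $\psi$ approach the indicator
of $[0,w/\sqrt L]$, we find $\delta_w(\tau)-\delta_w(\tau_1)\to0$.

We can now show that $e_L(\tau)\to0$. Fix a large $R$. By (\ref{eq:control})
with $R\sqrt L$ in place of $\sigma$, the region $|p|>R\sqrt L$ contributes
$O(R^{\gamma-2})$ to $e_L$. In the remaining region $|\varphi|\le C$. There
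the layers $w>4R\sqrt L$ enter only through $\delta_w'$, and contribute
$O(R^{-2})$ by (\ref{eq:layer}). The other layers contribute at most
$Cd_L(\tau)$, where
\[
d_L=L^{-1-\gamma}\langle\delta_w\ind_{w\le4R\sqrt L}\rangle .
\]
By dominated convergence $d_L(\tau)-d_L(\tau_1)\to0$. By (\ref{eq:layer}) and
the Cauchy--Schwarz inequality, $d_L(\tau_1)\le CR^\gamma u_L(\tau_1)$. Hence
\[
\limsup|e_L(\tau)|\le C[R^{\gamma-2}+R^\gamma u(\tau_1)].
\]
Let $\tau_1\to-\infty$ and then $R\to\infty$. Equation (\ref{eq:vL}) now
yields the equation for $v'$. The first integral in (\ref{eq:slow}) follows
because $u,v\to0$ at $-\infty$. The claim is proved.

For $3<\nu<\nu_*$, apply the claim with $\eps\to0$, seeds tending to zero
fast enough, $L=\eps^\beta$, and $t_0$ the first time that $h=h_\eps$. The
assumptions hold by (\ref{eq:memory}) and the upper bound in
(\ref{eq:second}). With $a=1$ and $B<0$, the solution of (\ref{eq:slow}) is a
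homoclinic loop whose maximum is $\mathcal A$. This completes (iii).

For $\nu_*<\nu<5$, let $Y(t)=\int_0^th\,\Omega\,dt'$ and fix a large constant
$K$. Since $Y\to\infty$, there is a first time $t_0$ at which
$Y=Kh\sqrt\Omega$. Let $L$ be the maximum of $h$ on $[0,t_0]$. If (iv)
failed, there would be a sequence with $\eps\to0$, $h(0)/h_\eps\to0$ and
$L\to0$.

This sequence satisfies the assumptions of the claim. Indeed, for $K$ large,
(\ref{eq:memory}) forces $L>h_\eps$, so $\eps/L^\gamma$ is bounded. The
equality at $t_0$ bounds $\int u_L^{1+\gamma}d\tau$. Also
(\ref{eq:apriori}) gives
\[
Y(t_0)\ge c\int_0^{t_0}h^{\gamma/2}|\dot h|\,dt\ge cL^{1+\gamma/2},
\]
so that $h(t_0)/L\ge c/K$.

We may pass to the limit in the equality at $t_0$, because the bound
$Y\le Kh\sqrt\Omega$ makes the distant past negligible. The result is
\[
\int_{-\infty}^0(a+u^\gamma)u\,d\tau=Ku\sqrt{a+u^\gamma}\,\Big|_{\tau=0}.
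\]
Now $B>0$. By (\ref{eq:slow}), the left side is at most
$v(0)/\min(1,\rho B)$, and $v^2\le I\max(1,\rho B)(a+u^\gamma)u^2$. Hence
\[
K\le\frac{\sqrt{I\max(1,\rho B)}}{\min(1,\rho B)} .
\]
Choosing $K$ larger than this gives a contradiction. This proves (iv) for
$\nu<5$.

For $5\le\nu\le\infty$ a direct argument controls late times as well. Here
$2\le\gamma\le5/2$, and $-\Phi'\ge ch\Omega$ for small $h$. Let
$\sigma=R\sqrt{h+\eps}$ with $R\ge2$. Let $\zeta$ be smooth and even, equal
to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Define $W=\int\chi f$ with
\[
\chi=\zeta\Big(\frac p\sigma\Big)
\Big[\frac{\sin\theta}p+\frac{h\sin2\theta}{4p^3}\Big].
\]
The second term cancels the harmonic $\cos2\theta$ in $\cL\chi$. For
$|p|\ge2\sigma$ one finds $\cL\chi=\cos\theta+h/2p^2+O(h^2/p^4)$, and
elsewhere $\cL\chi=O(1)$. So, uniformly in $R$,
\[
\cL\chi=\cos\theta+\frac h{4H_h+2\sigma^2}
+O\Big(\frac{\sigma^4}{(\sigma+|p|)^4}\Big).
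\]
The middle term is a function of $H_h$ with Lipschitz constant at most
$4h/\sigma^4$. Subtracting its value at $E_w$ in each layer bounds its
integral against $f-f_h$ by $4hD/\sigma^4$. To the last term we apply
(\ref{eq:control}) with $k=4$.

The derivative $\dot W$ also contains $\dot h\int f\partial_h\chi$. The
function $\partial_h\chi$ is odd in $p$ and bounded by
$CR^2(\sigma+|p|)^{-3}$, so (\ref{eq:control}) applies with $k=3$. Together
with (\ref{eq:speed}), these estimates give
\[
|\dot W-\Phi'|\le C\Big(1+\frac{R^2\sqrt D}{\sigma^3}\Big)
\Big[\sigma^\gamma\sqrt D+\frac D{\sigma^2}+h^{1+\gamma}\Big].
\]
The first factor is bounded, by (\ref{eq:apriori}) and
$\Omega\le\sigma^2/R^2$. The bracket is at most
\[
Ch\Omega\,[\sigma^\gamma/\sqrt\Omega+R^{-2}+h^\gamma/\Omega].
\]
At fixed $R$, $\sigma^{2\gamma}/\Omega\to0$ as $h,\eps\to0$. We fix $R$
large, and then $h_*$ small. For all small $\eps$,
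\begin{equation}
\dot W\le-ch\Omega\quad\text{whenever }h\le h_* ,
\label{eq:W}
\end{equation}
where $h_*$ does not depend on $\eps$. Since $W$ is bounded at fixed $\eps$,
and $h$ stays away from zero, $h$ exceeds $h_*$ at arbitrarily late times.
This completes (iv).

We turn finally to the rectangles $|\theta|<\Delta\theta$, $|p|<\Delta p$,
with $M_0=\sin\Delta\theta/\Delta\theta\to0$. Take for $F$ the homogeneous
water-bag of the same area. Then $\eps\to7-12U$, while $\cE$ and
$\|f(0)-F\|_1$ are $O(M_0)$. For $U>7/12$, the inequality $\Phi(h)\le\cE$
gives $M(t)=O(\sqrt{M_0})$ for all $t$.

For $U<7/12$ the energy $\cE$ is positive, so we must first show that the
instability is excited. After rescaling, $w^2=1/2$. Choose $\sigma$ with
$1+2\sigma^2=1/(1-\eps)$, so that $\int Fg'\sin^2\theta=1-\eps$. Direct
differentiation shows that $Z=\sigma X-V$ obeys
\[
\dot Z=\sigma Z+O(|h|\,\|f-F\|_1),\qquad Z(0)\ge cM_0 .
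\]
From here on, constants may depend on $U$. Estimate (\ref{eq:layer}) at zero
field gives $\|f-F\|_1\le C\sqrt{M_0+h^2}$. Comparison with free streaming
gives
\[
|M(t)|\le\|f(0)-F\|_1+\int_0^t(t-t')|h|\,dt' .
\]
Hence $h=O(M_0)$ on any fixed time interval, and
$Z(t)=e^{\sigma t}Z(0)+o(M_0)$ there. Suppose that $|h|\le K\sqrt{M_0}$ for
all times, along a sequence $M_0\to0$. Then $\dot Z-\sigma Z=O(M_0)$, and the
boundedness of $Z$ forces $|Z|\le C_KM_0$ for all $t$. This contradicts the
exponential growth. So $\sup_t|h|/\sqrt{M_0}\to\infty$.

The proof of (\ref{eq:W}) used the sign of $\cE$ only through
(\ref{eq:apriori}), which still holds when $\eps h^2\ge\cE$. It thus applies
for $h_1\le h\le h_*$, where $h_1=C\sqrt{M_0}$. Negative $h$ is covered by
the shift $\theta\to\theta+\pi$. In this range $\dot W\le-c|\dot h|$, and
$|W|\le Ch$ by (\ref{eq:control}) with $k=1$. An excursion from $h_1$ to a
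large multiple of $h_1$ lowers $W$ by more than $2Ch_1$. It therefore cannot
return to $h_1$ without first reaching $h_*$. Nor can it remain in
$[h_1,h_*]$ forever. This proves (vi).

In this Letter we have obtained an out-of-equilibrium phase diagram of the HMF
model from the Vlasov equation itself. The conservation of energy and of
phase-space areas bounds the magnetization from above. Monotone quantities
and the conservation of the action bound it from below. The sign of the single
integral $B(\nu)$ decides whether the peak magnetization sets in continuously,
and its zero is a tricritical point that needs no entropy principle. It
remains open whether the late-time amplitude jumps throughout $\nu_*<\nu<5$,
and what the exact dynamics does for strongly magnetized initial states.

\end{document}
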